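\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Plateau's Law for Planar Fractional Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $0<s<1$ and any number of chambers, we show that the only singular cone in the plane that can minimize the total fractional $s$-perimeter consists of three $120$ degree sectors, and that this cone does minimize. Cesaroni and Novaga proved this for $s$ close to $1$, and Savin and Valdinoci treated two chambers.

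We also prove that the interfaces of a planar minimizer are $C^{1,\gamma}$ up to its singular points. Thus the planar isoperimetric clusters of Colombo and Maggi are finite networks of curves meeting in threes at $120$ degrees. This regularity proof adapts the decomposition into arcs and radii from Heilman's work on the noise stability of three sets.
\end{abstract}

\maketitle

\section{Introduction}

Soap films meet in threes at angles of $120$ degrees. This observation of Plateau was proven for minimizing clusters in $\R^3$ by Taylor \cite{Taylor}; for the planar theory, see \cite{Morgan}. In this paper we prove the planar law when length is replaced by the fractional perimeter.

Fix $0<s<1$ and put $K(x):=|x|^{-n-s}$ on $\R^n$. The fractional perimeter of a set $E$ is $\int_E\int_{E^c}K(x-y)\dd x\dd y$. In 2010, Caffarelli, Roquejoffre and Savin \cite{CRS} reduced the regularity of its local minimizers to the classification of minimizing cones. Savin and Valdinoci \cite{SV} then showed that the only nontrivial minimizing cones in $\R^2$ are half-planes. Singular minimizing cones have recently been found in $\R^7$ for small $s$ \cite{Pal} and in $\R^8$ for all $s$ \cite{dPW}. These results concern one set and its complement. Much less is known for three or more sets.

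\subsection{Minimizing Cones}

Let $N\geq2$ and let $v_1,\ldots,v_N$ be the standard basis of $\R^N$. A \emph{partition} is a measurable map $f\colon\R^n\to\{v_1,\ldots,v_N\}$, and its \emph{chambers} are the sets $\{f=v_i\}$. The sum of their fractional perimeters in an open set $\Omega$ is
\begin{equation}\label{eq:energy}
\En(f;\Omega):=\frac12\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}
|f(x)-f(y)|^2K(x-y)\dd x\dd y.
\end{equation}
We say $f$ is \emph{almost minimizing} in $\Omega$ if there are $\Lambda\geq0$ and $r_0>0$ such that $\En(f;B)<\infty$ and
\begin{equation}\label{eq:almost}
\En(f;B)\leq\En(f';B)+\Lambda\int|f-f'|
\end{equation}
for every ball $B\Subset\Omega$ of radius less than $r_0$ and every partition $f'$ equal to $f$ outside $B$. We say $f$ is \emph{minimizing} if this holds with $\Lambda=0$ for all balls in $\R^n$. A \emph{cone} is a partition invariant under positive dilations. An \emph{isoperimetric cluster} minimizes $\En(f;\R^n)$ when the volumes of the first $N-1$ chambers are prescribed positive numbers.

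The boundary $\partial f$ is the set of points near which $f$ is not almost everywhere constant. A point of $\partial f$ is \emph{regular} if, near it, $f$ takes two values separated by a $C^1$ hypersurface. Otherwise it is \emph{singular}. From now on $n=2$, unless stated otherwise.

In 2017, Colombo and Maggi \cite{CM} proved that isoperimetric clusters exist, and that in the plane they have finitely many singular points. The shape of these singularities was left open. In 2020, Cesaroni and Novaga \cite{CN} showed, by comparison with the classical problem, that for $s$ sufficiently close to $1$ the only singular minimizing cone is the \emph{triple junction} $Y$. This cone consists of three $120$ degree sectors with three different labels; we write $Y$ for any rotation or relabeling of it. To our knowledge, for the remaining $s$ it was not known whether $Y$ is minimizing, or whether four or more interfaces can meet at a point. Our first result answers both questions.

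\begin{theorem}[\textbf{Classification of Planar Minimizing Cones}]\label{thm:cones}
Let $0<s<1$ and $N\geq2$. A cone in $\R^2$ is minimizing if and only if it is constant, a pair of complementary half-planes, or a triple junction $Y$.
\end{theorem}

The two known arguments do not extend directly. For length, two rays meeting at less than $120$ degrees can be shortened without regard to the other rays. For \eqref{eq:energy}, all sectors interact, with both signs. The proof in \cite{SV} takes the union and intersection of a set with a translate, and these operations have no counterpart for three symmetric labels.

\subsection{Regularity of Triple Junctions}

Theorem \ref{thm:cones} does not prevent the interfaces from spiraling slowly around a singular point. Our second result excludes this. We know of no earlier proof, even for $s$ close to $1$.

\begin{theorem}[\textbf{Plateau's Law in the Plane}]\label{thm:plateau}
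Let $0<s<1$ and let $f$ be almost minimizing in $\Omega\subseteq\R^2$. Near each singular point $x\in\Omega$, the set $\partial f$ consists of three arcs that meet only at $x$ and separate three different chambers. For some $\gamma>0$, these arcs are $C^{1,\gamma}$ up to $x$, where they form angles of $120$ degrees. In particular, the tangent cone at $x$ is unique.

An isoperimetric cluster with $N\geq3$ has a finite, even and nonzero number of such points.
\end{theorem}

Two further consequences are proven in the appendices.

\begin{corollary}[Entire Minimizers]\label{cor:entire}
Every minimizing partition of $\R^2$ is a translate of one of the cones in Theorem \ref{thm:cones}.
\end{corollary}

\begin{corollary}[Higher Dimensions]\label{cor:product}
For all $n\geq3$ and $0<s<1$, the partition $Y\times\R^{n-2}$ is minimizing. So singular sets of dimension $n-2$ occur for every $s$.
\end{corollary}

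\subsection{Discussion of the Proofs}

Our proof of Theorem \ref{thm:plateau} draws on Heilman's proof \cite{Heilman} that $Y$ optimizes Gaussian noise stability for a range of correlations. He writes the interaction of the sets as an integral over pairs of concentric circles, on which the sets are replaced by arcs. The separate pieces of this integral need not be optimized by $Y$. He therefore estimates the arcs jointly, integrates over both radii, and only then examines the resulting radial operator. Our proof of Theorem \ref{thm:cones} resembles this plan in its joint estimate and its integration over two radii.

For Theorem \ref{thm:cones}, the steps are as follows.
\begin{itemize}
\item Pull one sector away from the vertex by a distance $\varepsilon$ along its bisector, and let its neighbors fill the gap. As in \cite{SV}, cutting off this motion costs $O(\varepsilon^2)$, which is smaller than the effect $\varepsilon^{2-s}$ of the vertex. (See Proposition \ref{prop:retract}.)
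\item Write the coefficient of $\varepsilon^{2-s}$ as an integral over the remaining arcs, with one kernel for each edge of the sector. (See Lemma \ref{lem:Z}.)
\item Compare the two kernels. The comparison fails for some pairs of radii, but it holds after both radii are integrated. (See Lemma \ref{lem:joint}.) This leaves $Y$ as the only possible singular cone.
\item Show that a double bubble has a singular point. Its tangent cone must be $Y$, so $Y$ is minimizing. (See Lemma \ref{lem:earnshaw}.)
\end{itemize}

For Theorem \ref{thm:plateau}, the steps are as follows.
\begin{itemize}
\item Near a singular point, each circle is divided into three arcs. Compute the interaction of two circles exactly, and integrate over their radii. (See Lemmas \ref{lem:circles} and \ref{lem:weak}.)
\item Show that the linearized radial operator annihilates no function of linear growth in $\log r$, apart from rotations. (See Proposition \ref{prop:liouville}.)
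\item Deduce decay towards one cone by compactness, in the spirit of Allard and Almgren \cite{AA}.
\end{itemize}

Our kernel is homogeneous, so explicit monotonicity arguments take the place of the numerical certificates in \cite{Heilman}. Homogeneity was used in a related way for the Jacobi operator of nonlocal Lawson cones in \cite{DdPW}.

\subsection{Possible Future Work}

\begin{itemize}
\item We do not treat the weighted sums of perimeters in \cite{CN}. There the sector should presumably move along a ray other than its bisector.
\item The analogue of Taylor's theorem in $\R^3$ seems to need new ideas, since the interfaces of a cone need not be flat.
\item Our proof gives no explicit value of $\gamma$.
\end{itemize}

\section{Part I. Preliminaries on Minimizing Cones}

We use the following regularity theory from \cite[Theorem 1.1 and Section 3]{CM}. It extends \cite{CRS} to partitions, and part (iii) combines the infiltration lemma of \cite{CM} with the flatness theorem of \cite{CRS,CG}. The arguments for (ii)--(iv) are local; see also \cite{CN}.

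\begin{theorem}\label{thm:known}
There is $\gamma_0\in(0,1)$ such that the following hold in $\R^2$.
\begin{enumerate}
\item[(i)] Isoperimetric clusters exist for all prescribed areas. They are almost minimizing in $\R^2$, and their boundaries are bounded.
\item[(ii)] If $f$ is almost minimizing in $\Omega$, its singular set is locally finite in $\Omega$. If $x\in\partial f\cap\Omega$ and $r_k\downarrow0$, a subsequence of $f(x+r_k\,\cdot)$ converges in $L^1_{\rm loc}$ to a nonconstant minimizing cone, called a tangent cone.
\item[(iii)] Let $f_k\to f_\infty$ in $L^1_{\rm loc}$, where the $f_k$ are rescalings as in (ii) or are minimizing. Near a point outside $\partial f_\infty$, we have $f_k=f_\infty$ for large $k$. Near a regular point of $f_\infty$, for large $k$, the partition $f_k$ takes the same two values as $f_\infty$, separated by a graph. These graphs are bounded in $C^{1,\gamma_0}$ and converge in $C^1$ to $\partial f_\infty$.
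\item[(iv)] The minimizing partitions form a compact subset of $L^1_{\rm loc}$. Let $f$ be minimizing, let $F$ be its bounded extension to $\{z>0\}$ with $\operatorname{div}(z^{1-s}\nabla F)=0$, and put
\[
\Theta_f(x,r):=r^{s-2}\int_{B_r^+(x,0)}z^{1-s}|\nabla F|^2.
\]
This quantity is nondecreasing in $r$, and it is constant exactly when $f(x+\cdot)$ is a cone. It is continuous under $L^1_{\rm loc}$ convergence of minimizing partitions.
\end{enumerate}
\end{theorem}

Part (iv) is needed only in Appendix \ref{app:entire}. By (iii), a tangent cone at a singular point is never a pair of half-planes.

The singular set of a minimizing cone is locally finite and dilation invariant, so it is contained in $\{0\}$. Hence the boundary of the cone is a finite union of rays. These rays cut the plane into sectors, and adjacent sectors have different labels.

\section{The radial reduction}\label{sec:reduction}

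Let $f$ be a nonconstant minimizing cone, and let $S$ be any of its sectors with opening at most $\pi$. After a rotation,
\[
S=\{x\in\R^2\colon x_1>\omega|x_2|\},\qquad\omega\geq0.
\]
Let $v_a$ be the value of $f$ on $S$. Let $v_b$ and $v_c$ be its values across the upper and lower edges of $S$, respectively. Then $a\notin\{b,c\}$, but $b=c$ is allowed. Define
\[
g:=\begin{cases}
v_a&\text{on }S,\\
v_b&\text{on }\{x_2>0\}\setminus S,\\
v_c&\text{on }\{x_2<0\}\setminus S,
\end{cases}
\qquad\qquad h:=f-g.
\]
Our goal is to show that $h=0$.

Choose $\omega'<\omega$ so close to $\omega$ that $h$ vanishes on a conical neighborhood of $S'\setminus\{0\}$, where $S':=\{x_1\geq\omega'|x_2|\}$. Then
\begin{equation}\label{eq:decay}
(K*|h|)(x)\leq C|x|^{-s},\qquad(|\nabla K|*|h|)(x)\leq C|x|^{-1-s},\qquad\forall\,x\in S'\setminus\{0\}.
\end{equation}
On $S'$, put $U:=\ip{v_b-v_a}{K*h}$ where $x_2>0$, and $U:=\ip{v_c-v_a}{K*h}$ where $x_2<0$. This function is homogeneous of degree $-s$. Define
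\begin{equation}\label{eq:Zdef}
Z:=\int_\R\partial_1U(1+\omega|t|,t)\dd t.
\end{equation}
The integral converges absolutely by \eqref{eq:decay}.

\begin{proposition}[Retraction of a sector]\label{prop:retract}
We have $Z\leq0$.
\end{proposition}

\begin{proof}
Let $\varphi$ be smooth with compact support in a ball $B$. For small $\varepsilon$, put
\[
\Phi_\varepsilon(x):=x+\varepsilon\varphi(x)(1,0),\qquad
g_\varepsilon:=g\circ\Phi_\varepsilon^{-1},\qquad
f_\varepsilon:=g_\varepsilon+h,\qquad
\chi(t):=\varphi(\omega|t|,t).
\]
The map $\Phi_\varepsilon$ preserves horizontal lines. So $g_\varepsilon$ is given by the same formula as $g$, with $S$ replaced by $\{x_1>\omega|x_2|+\varepsilon\chi(x_2)\}$.

Assume either that $\varepsilon\varphi\geq0$ or that $\varphi$ vanishes near the origin. In both cases $g_\varepsilon-g$ is supported in $S'$ for small $\varepsilon$. Since $h=0$ there, $f_\varepsilon$ is a partition. Expanding the square in \eqref{eq:energy} gives
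\begin{equation}\label{eq:split}
\En(f_\varepsilon;B)-\En(f;B)=\En(g_\varepsilon;B)-\En(g;B)-2\int\ip{g_\varepsilon-g}{K*h}.
\end{equation}

Change variables by $\Phi_\varepsilon$ in $\En(g_\varepsilon;B)$. The integrand becomes that of $\En(g;B)<\infty$, multiplied by
\[
(1+\varepsilon\partial_1\varphi(x))(1+\varepsilon\partial_1\varphi(y))
\left|\frac{x-y}{|x-y|}+\varepsilon\frac{\varphi(x)-\varphi(y)}{|x-y|}(1,0)\right|^{-2-s}.
\]
The first two $\varepsilon$-derivatives of this factor are bounded uniformly in $x,y$. Hence
\[
\En(g_\varepsilon;B)-\En(g;B)=\varepsilon\Gamma(\varphi)+O(\varepsilon^2),
\]
where $\Gamma$ is linear and does not depend on $B$. The last integral in \eqref{eq:split} equals
\[
\int_\R\int_0^{\varepsilon\chi(t)}U(\omega|t|+r,t)\dd r\dd t.
\]
By Taylor's formula in $r$,
\begin{equation}\label{eq:expansion}
\En(f_\varepsilon;B)-\En(f;B)=\varepsilon\mathcal D(\varphi)-2R(\varepsilon)+O(\varepsilon^2),
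\end{equation}
where
\begin{align*}
\mathcal D(\varphi)&:=\Gamma(\varphi)-2\int_\R\chi(t)U(\omega|t|,t)\dd t,\\
R(\varepsilon)&:=\int_\R\int_0^{\varepsilon\chi(t)}(\varepsilon\chi(t)-r)\,\partial_1U(\omega|t|+r,t)\dd r\dd t.
\end{align*}

Suppose $\varphi$ vanishes near the origin. Then $R(\varepsilon)=O(\varepsilon^2)$ and both signs of $\varepsilon$ are allowed, so minimality gives $\mathcal D(\varphi)=0$.

Now let $0\leq\varphi\leq1$ with $\varphi=1$ near the origin, and let $\varepsilon>0$. The previous case gives $\mathcal D(\varphi-\varphi(2\,\cdot))=0$. Since $g$ and $h$ are dilation invariant, $\mathcal D(\varphi(2\,\cdot))=2^{s-1}\mathcal D(\varphi)$. Therefore $\mathcal D(\varphi)=0$ in this case too.

By \eqref{eq:decay}, replacing $\chi$ by $1$ changes $R(\varepsilon)$ by $O(\varepsilon^2)$. By homogeneity, $\int_\R\partial_1U(\omega|t|+r,t)\dd t=r^{-s}Z$ for $r>0$. So \eqref{eq:expansion} becomes
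\[
0\leq\En(f_\varepsilon;B)-\En(f;B)=-\frac{2Z}{(1-s)(2-s)}\,\varepsilon^{2-s}+O(\varepsilon^2).
\]
Letting $\varepsilon\downarrow0$ gives $Z\leq0$.
\end{proof}

We next separate the radial and angular variables in $Z$. The rays in the two open half-planes outside $\overline S$ are $\{(-\lambda t',\pm t')\colon t'>0\}$, with $\lambda>-\omega$. Let $h_\pm(\lambda)$ be the value of $h$ on such a ray. For $\lambda>-\omega$, define
\begin{equation}\label{eq:Gdef}
\begin{aligned}
G_{\rm n}(\lambda)&:=\int_0^\infty\!\!\int_0^\infty K(1+\omega t+\lambda t',\,t-t')\dd t\dd t',\\
G_{\rm f}(\lambda)&:=\int_0^\infty\!\!\int_0^\infty K(1+\omega t+\lambda t',\,t+t')\dd t\dd t'.
\end{aligned}
\end{equation}
These measure the interaction of the ray with the near and far edges of $S+(1,0)$. Locally uniformly in $\lambda$, the arguments of $K$ have length at least a constant times $1+t+t'$. So the integrals converge, and we may differentiate under the integral sign.

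\begin{lemma}[Angular formula]\label{lem:Z}
We have
\begin{align*}
Z=&-\int_{-\omega}^\infty\Big(\ip{v_a-v_b}{h_+}G_{\rm n}'+\ip{v_a-v_c}{h_+}G_{\rm f}'\Big)\dd\lambda\\
&-\int_{-\omega}^\infty\Big(\ip{v_a-v_c}{h_-}G_{\rm n}'+\ip{v_a-v_b}{h_-}G_{\rm f}'\Big)\dd\lambda.
\end{align*}
\end{lemma}

\begin{proof}
In \eqref{eq:Zdef}, write $\partial_1(K*h)(x)=\int\partial_1K(x-y)h(y)\dd y$. Substitute $y=(-\lambda t',\pm t')$, so that $\dd y=t'\dd t'\dd\lambda$. Since $K$ is even in its second variable and
\[
t'\,\partial_1K(1+\omega t+\lambda t',\cdot)=\partial_\lambda\big[K(1+\omega t+\lambda t',\cdot)\big],
\]
integration in $t$ and $t'$ gives the formula. Fubini's Theorem applies by \eqref{eq:decay}.
\end{proof}

\section{The joint arc inequality}

The coefficient of $G_{\rm f}'$ in Lemma \ref{lem:Z} can have either sign. We therefore estimate the two edges together.

\begin{lemma}[Joint arc inequality]\label{lem:joint}
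For all $\omega\geq0$ and $\lambda>-\omega$,
\[
-G_{\rm n}'(\lambda)>|G_{\rm f}'(\lambda)|.
\]
\end{lemma}

\begin{proof}
First let $\lambda\geq0$. Then $w_1:=1+\omega t+\lambda t'$ is positive. The function
\[
-\partial_1K(w_1,w_2)=(2+s)\,w_1(w_1^2+w_2^2)^{-2-s/2}
\]
is positive and strictly decreasing in $|w_2|$. Since $|t-t'|<t+t'$, we obtain $-G_{\rm n}'>-G_{\rm f}'>0$.

Now let $-\omega<\lambda<0$. Here $w_1$ changes sign, so we carry out both radial integrations first. Define
\[
L(\mu):=\int_0^\infty\int_{\mu w_2}^\infty K(1+w_1,w_2)\dd w_1\dd w_2,\qquad\forall\,\mu\in\R.
\]
The domain of integration stays away from $(-1,0)$. Hence $L$ is finite, smooth, positive and decreasing.

The map $(t,t')\mapsto(\omega t+\lambda t',t-t')$ has Jacobian of absolute value $\omega+\lambda$. Its image is the sector spanned by $(\omega,1)$ and $(\lambda,-1)$, which we split along the positive horizontal axis. The map $(t,t')\mapsto(\omega t+\lambda t',t+t')$ has Jacobian $\omega-\lambda$, and its image is the sector spanned by $(\omega,1)$ and $(\lambda,1)$. Therefore
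\[
G_{\rm n}(\lambda)=\frac{L(\lambda)+L(\omega)}{\omega+\lambda},\qquad
G_{\rm f}(\lambda)=\frac{L(\lambda)-L(\omega)}{\omega-\lambda}.
\]
Adding and subtracting,
\[
G_{\rm n}+G_{\rm f}=2\,\frac{\omega L(\lambda)+|\lambda|L(\omega)}{\omega^2-\lambda^2},\qquad
G_{\rm n}-G_{\rm f}=2\,\frac{\omega L(\omega)+|\lambda|L(\lambda)}{\omega^2-\lambda^2}.
\]
On $(-\omega,0)$, both numerators are positive and decreasing. The denominator is positive and has positive derivative. So $(G_{\rm n}\pm G_{\rm f})'<0$, as required.
\end{proof}

\begin{corollary}\label{cor:h}
In the setting of Section \ref{sec:reduction}, $f=g$ almost everywhere.
\end{corollary}

\begin{proof}
If $h_+(\lambda)\neq0$, then $h_+(\lambda)=v_i-v_b$ for some $i\neq b$. The pair
$\big(\ip{v_a-v_b}{h_+},\ip{v_a-v_c}{h_+}\big)$ is then given by the following table.
\[
\begin{array}{c|ccc}
&i=a&i=c&i\notin\{a,b,c\}\\\hline
b\neq c&(2,1)&(1,-1)&(1,0)\\
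b=c&(2,2)&\text{does not occur}&(1,1)
\end{array}
\]
In each case the first entry is positive and at least the absolute value of the second. By Lemma \ref{lem:joint}, every such $\lambda$ contributes positively to $Z$ in Lemma \ref{lem:Z}. The same holds for $h_-$, with $b$ and $c$ exchanged. Since $Z\leq0$ by Proposition \ref{prop:retract}, $h$ vanishes almost everywhere.
\end{proof}

\section{Classification of minimizing cones}

To prove that $Y$ is minimizing, we need to know that some singular point exists. The next argument is the one behind Earnshaw's theorem in electrostatics.

\begin{lemma}[Existence of a singular point]\label{lem:earnshaw}
An isoperimetric cluster $f$ with $N\geq3$ has a singular point.
\end{lemma}

\begin{proof}
Suppose not. Then $\partial f$ is a compact one-dimensional $C^1$ manifold, hence a finite union of disjoint Jordan curves. Let $D$ be the region enclosed by an innermost curve. There are $a\neq b$ such that $f=v_a$ on $D$ and $f=v_b$ on the rest of a neighborhood of $\overline D$. Put
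\[
h:=f-v_b-(v_a-v_b)\1_D,\qquad f_w:=v_b+h+(v_a-v_b)\1_{D+w}.
\]
The function $h$ vanishes near $\overline D$. So for small $w\in\R^2$, $f_w$ is a partition with the same areas as $f=f_0$. Expanding the square in \eqref{eq:energy},
\[
\En(f_w;\R^2)=\text{constant}-2\int_{D+w}K*\rho,\qquad\rho:=\ip{v_a-v_b}{h}.
\]
The values of $h$ have the form $v_i-v_b$, so $\rho\geq0$. Also $\rho=1$ on a third chamber, which has positive measure. Away from the origin, $\Delta K=(2+s)^2|x|^{-4-s}>0$. Thus $w\mapsto\En(f_w;\R^2)$ has negative Laplacian at $w=0$, contradicting minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Let $f$ be a nonconstant minimizing cone. It has a sector $S$ of opening at most $\pi$, and $f=g$ by Corollary \ref{cor:h}. If $b=c$, then $f$ has two chambers, and they are half-planes by \cite{SV}.

If $b\neq c$, then $f$ has exactly three sectors, with different labels. The two sectors other than $S$ have equal openings, less than $\pi$. Applying the same conclusion with one of them in place of $S$ shows that all three openings agree. So $f=Y$.

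For the converse, take an isoperimetric cluster with $N=3$, using Theorem \ref{thm:known}(i). It has a singular point by Lemma \ref{lem:earnshaw}. A tangent cone there is minimizing, and it is neither constant nor a pair of half-planes. By the first part it is $Y$. Hence $Y$ is minimizing when $N=3$. Half-planes are minimizing when $N=2$ by \cite{CRS}, and constants have zero energy.

Finally, additional labels do not help a competitor. Merging them into one of the labels used by the cone preserves the exterior data and does not increase the integrand of \eqref{eq:energy}.
\end{proof}

\section{Part II. Preliminaries on Triple Junctions}

In this part, $f$ is almost minimizing near the origin, and the origin is a singular point. We identify $\R^2$ with $\mathbb C$, write $x=e^{\ell+i\theta}$, and take the index $j$ modulo $3$.

Let $p=(p_0,p_1,p_2)\in\R^3$ satisfy $|p_{j+1}-p_j|<2\pi/3$ for all $j$. We denote by $f_p$ the partition of the circle that equals $v_1,v_2,v_3$ on the respective arcs
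\[
I_j(p):=\Big(\frac{2\pi j}3+p_j,\ \frac{2\pi(j+1)}3+p_{j+1}\Big),\qquad j=0,1,2.
\]

\begin{lemma}[Three arcs]\label{lem:arcs}
After relabeling, there are $\ell_0\in\R$ and a $C^1$ map $p\colon(-\infty,\ell_0]\to\R^3$ such that $f(e^{\ell+i\theta})=f_{p(\ell)}(\theta)$ for $\ell\leq\ell_0$. The derivatives $p_j'$ are bounded in $C^{\gamma_0}$. As $\ell\to-\infty$, we have $p_j'\to0$ and $p_{j+1}-p_j\to0$.
\end{lemma}

\begin{proof}
By Theorems \ref{thm:cones} and \ref{thm:known}(ii), every sequence $r_k\downarrow0$ has a subsequence along which $f(r_k\,\cdot)$ converges to a triple junction. Apply Theorem \ref{thm:known}(iii) on the annulus $1/3\leq|x|\leq3$. Since the sequence was arbitrary, for all small $r$ the boundary of $f(r\,\cdot)$ in this annulus consists of three graphs over the radial variable. They are uniformly bounded in $C^{1,\gamma_0}$, and their $C^1$ distance from the set of triple junctions tends to zero with $r$. The graphs and their labels agree on overlapping annuli, so they define $p$.
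\end{proof}

Decrease $\ell_0$ so that \eqref{eq:almost} holds in the ball of radius $e^{\ell_0}$ and
\begin{equation}\label{eq:small}
|p_j'|\leq1,\qquad|p_{j+1}-p_j|\leq1/2.
\end{equation}
Extend $p$ by $p(\ell):=p(\ell_0)$ for $\ell>\ell_0$, and redefine $f$ there by $f(e^{\ell+i\theta}):=f_{p(\ell)}(\theta)$. Consider a competitor $f'$ that differs from $f$ only where $\ell<\ell_0-1$. The redefinition changes its energy difference by at most $C\int|f-f'|$. So \eqref{eq:almost} still holds for these competitors, with a larger $\Lambda$.

Put
\[
\kappa:=1-\frac s2,\qquad k(u,\theta):=(2\cosh u-2\cos\theta)^{-1-s/2}.
\]
For $x=e^{\ell+i\theta}$ and $y=e^{\ell'+i\theta'}$, we always write $u=\ell'-\ell$. Then
\begin{equation}\label{eq:polar}
K(x-y)\dd x\dd y=k(u,\theta-\theta')\dd\theta\dd\theta'\dd\nu,\qquad
\dd\nu:=e^{\kappa(\ell+\ell')}\dd\ell\dd\ell'.
\end{equation}
For $u\neq0$, define
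\begin{gather*}
\Psi(u;p,q):=\int_0^{2\pi}\!\!\int_0^{2\pi}k(u,\theta-\theta')\,|f_p(\theta)-f_q(\theta')|^2\dd\theta\dd\theta',\\
\Pi_0(u,r):=\int_0^r(r-t)\,k(u,t)\dd t,\qquad
\Pi_1(u,r):=\int_0^r(r-t)\,k(u,2\pi/3+t)\dd t.
\end{gather*}

\begin{lemma}[Interaction of two circles]\label{lem:circles}
We have
\[
\Psi(u;p,q)-\Psi(u;0,0)=\sum_j\Big(4\Pi_0(u,q_j-p_j)-2\Pi_1(u,q_{j+1}-p_j)-2\Pi_1(u,p_{j+1}-q_j)\Big).
\]
\end{lemma}

\begin{proof}
We suppress $u$. Since $\Pi_0$ is even and $\Pi_0''=k$,
\begin{align*}
\iint_{I_j(p)\times I_j(q)}k(\theta-\theta')\dd\theta\dd\theta'
={}&\Pi_0(2\pi/3+p_{j+1}-q_j)+\Pi_0(2\pi/3+q_{j+1}-p_j)\\
&-\Pi_0(q_j-p_j)-\Pi_0(q_{j+1}-p_{j+1}).
\end{align*}
Also $\Pi_0(2\pi/3+r)=\Pi_0(2\pi/3)+\Pi_0'(2\pi/3)r+\Pi_1(r)$. The terms linear in $r$ cancel when we sum over the three arcs. Now use $|f_p-f_q|^2=2-2\ip{f_p}{f_q}$.
\end{proof}

For $\psi\colon\R\to\R^3$, write
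\[
D_j\psi:=\psi_j(\ell')-\psi_j(\ell),\qquad D_j^+\psi:=\psi_{j+1}(\ell')-\psi_j(\ell).
\]
Put $k_0(u):=k(u,0)$ and $k_1(u):=k(u,2\pi/3)$, and define
\[
\alpha_j(\ell,\ell'):=\int_0^1k(u,tD_jp)\dd t,\qquad
\beta_j(\ell,\ell'):=\int_0^1k(u,2\pi/3+tD_j^+p)\dd t.
\]
If $|u|\leq1$, then $|D_jp|\leq|u|$ and $|D_j^+p|\leq3/2<2\pi/3$ by \eqref{eq:small}. Consequently,
\begin{equation}\label{eq:coeff}
C^{-1}|u|^{-2-s}\1_{\{|u|\leq1\}}\leq\alpha_j\leq k_0(u),\qquad0\leq\beta_j\leq Ce^{-(1+s/2)|u|}.
\end{equation}

\begin{lemma}[Radial equation]\label{lem:weak}
If $\psi\colon\R\to\R^3$ is Lipschitz with compact support in $(-\infty,\ell_0-1)$, then
\begin{equation}\label{eq:weak}
\Big|\sum_j\iint\big(\alpha_jD_jp\,D_j\psi-\beta_jD_j^+p\,D_j^+\psi\big)\dd\nu\Big|\leq C\int e^{2\ell}|\psi(\ell)|\dd\ell,
\end{equation}
where $C$ does not depend on $\psi$.
\end{lemma}

\begin{proof}
Replace $p$ by $p+\varepsilon\psi$. By \eqref{eq:polar}, Lemma \ref{lem:circles} and symmetry in $(\ell,\ell')$, the energy changes by
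\[
2\sum_j\iint\Big[\Pi_0\big(u,D_j(p+t\psi)\big)-\Pi_1\big(u,D_j^+(p+t\psi)\big)\Big]_{t=0}^{t=\varepsilon}\dd\nu.
\]
The integrand vanishes unless $\ell$ or $\ell'$ lies in the support of $\psi$. For small $t$, the $t$-derivative of the bracket, multiplied by the density of $\nu$, is $O(|u|^{-s})$ for $|u|\leq1$ and $O(|u|e^{-s|u|})$ for $|u|\geq1$. So we may differentiate at $\varepsilon=0$, and the derivative is twice the sum in \eqref{eq:weak}. The set on which the partition changes has area at most $C|\varepsilon|\int e^{2\ell}|\psi|\dd\ell$. Apply \eqref{eq:almost} with both signs of $\varepsilon$.
\end{proof}

\section{The radial operator}

Linearizing \eqref{eq:weak} at $p=0$ gives the equation
\begin{equation}\label{eq:linear}
\sum_j\iint\big(k_0D_j\phi\,D_j\psi-k_1D_j^+\phi\,D_j^+\psi\big)\dd\nu=0,\qquad\forall\,\psi\in C_c^\infty(\R;\R^3).
\end{equation}
It splits into one equation for the rotation of the three arcs and one for their lengths. We will see that the corresponding Fourier multipliers are
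\begin{align*}
m_0(\tau)&:=\mathrm{p.v.}\int_\R2e^{\kappa u}(k_0-k_1)(1-e^{i\tau u})\dd u,\\
m_1(\tau)&:=\mathrm{p.v.}\int_\R e^{\kappa u}\big[(2k_0+k_1)(1-e^{i\tau u})-3k_1\big]\dd u.
\end{align*}
The kernels decay exponentially, so $m_0$ and $m_1$ are smooth on $\R$, with polynomially bounded derivatives.

\begin{lemma}[Zeros of the multipliers]\label{lem:symbols}
The function $m_0$ vanishes only at $\tau=0$, and $m_0'(0)\neq0$. The function $m_1$ has no real zero.
\end{lemma}

\begin{proof}
Since $k_0>k_1$, we have $\operatorname{Re}m_0(\tau)>0$ for $\tau\neq0$. Also
\[
m_0'(0)=-4i\int_0^\infty u\sinh(\kappa u)(k_0-k_1)\dd u\neq0.
\]
Next, $m_1(0)<0$ and
\[
\operatorname{Im}m_1(\tau)=-2\int_0^\infty W(u)\sin(\tau u)\dd u,\qquad W(u):=\sinh(\kappa u)\,(2k_0+k_1)(u).
\]
Here $W>0$, and $uW(u)$ is integrable. It suffices to show that $W$ is strictly decreasing. Indeed, splitting the integral at the zeros of $\sin(\tau u)$ then gives an alternating series with strictly decreasing terms, whose sum is not zero.

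Write $X:=\cosh u$, so that $k_0=(2X-2)^{-1-s/2}$ and $k_1=(2X+1)^{-1-s/2}$. Since $2k_0/(2k_0+k_1)\geq2/3$,
\[
-\frac{(2k_0+k_1)'}{2k_0+k_1}
\geq\sinh u\Big(\frac{2/3}{X-1}+\frac{1/3}{X+1/2}\Big)
=\frac{X+1}{X+1/2}\coth u>\coth u.
\]
Since $t\coth t$ is increasing and $\kappa<1$, we have $\kappa\coth(\kappa u)\leq\coth u$. Hence $W'<0$.
\end{proof}

\begin{proposition}[Kernel of the radial operator]\label{prop:liouville}
Let $\phi\in H^{(1+s)/2}_{\rm loc}(\R;\R^3)$ satisfy \eqref{eq:linear} and $|\phi(\ell)|\leq C(1+|\ell|)$. Then $\phi_0,\phi_1,\phi_2$ are all equal to the same constant.
\end{proposition}

\begin{proof}
A common translation of $\ell$ and $\ell'$ multiplies $\nu$ by a constant. So translates of $\phi$ solve \eqref{eq:linear}, and so do its mollifications. We may thus assume that $\phi$ is smooth and that each of its derivatives grows at most linearly. Then \eqref{eq:linear} says that, for all $j$ and $\ell$,
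\[
\mathrm{p.v.}\!\int e^{\kappa u}\Big[2k_0\big(\phi_j(\ell)-\phi_j(\ell+u)\big)
-k_1\big(2\phi_j(\ell)-\phi_{j+1}(\ell+u)-\phi_{j-1}(\ell+u)\big)\Big]\dd u=0.
\]
Put $w:=(\phi_0+\phi_1+\phi_2)/3$ and $z_j:=\phi_j-w$, so that $z_{j+1}+z_{j-1}=-z_j$. Taking Fourier transforms of tempered distributions gives $m_0\widehat w=0$ and $m_1\widehat{z_j}=0$. By Lemma \ref{lem:symbols}, $z_j=0$ and $\tau\widehat w=0$. So $w$ is constant.
\end{proof}

\section{Regularity of triple junctions}

For a continuous map $\phi\colon\R\to\R^3$, define
\[
d_\phi(\ell):=\max_j|\phi_{j+1}(\ell)-\phi_j(\ell)|+\max_j\operatorname*{osc}_{[\ell-1,\ell]}\phi_j.
\]
The function $d_p$ is continuous. It is at most $2$ by \eqref{eq:small}, and it tends to zero at $-\infty$ by Lemma \ref{lem:arcs}.

\begin{proposition}[Decay]\label{prop:decay}
There are $\mu>0$ and $C<\infty$ such that $d_p(\ell)\leq Ce^{\mu\ell}$ for all $\ell\in\R$.
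\end{proposition}

\begin{proof}
Suppose not. For each integer $m\geq1$, choose $t_m$ with $d_p(t_m)>me^{t_m/m}$. Let $\ell_m$ maximize $\ell\mapsto d_p(\ell)e^{-|\ell-t_m|/m}$, and put $\delta_m:=d_p(\ell_m)$. The triangle inequality gives
\begin{equation}\label{eq:selection}
\delta_m\geq me^{\ell_m/m},\qquad d_p(\ell_m+\ell)\leq\delta_me^{|\ell|/m},\qquad\forall\,\ell\in\R.
\end{equation}
Since $\delta_m\leq2$, it follows that $\ell_m\to-\infty$. Hence $\delta_m\to0$ and $e^{s\ell_m}/\delta_m\to0$.

Define
\[
\phi^m_j(\ell):=\frac{p_j(\ell_m+\ell)-p_0(\ell_m)}{\delta_m}.
\]
Then $d_{\phi^m}(0)=1$. Summing oscillations over unit intervals in \eqref{eq:selection},
\begin{equation}\label{eq:growth}
|\phi^m(\ell)|\leq C(1+|\ell|)e^{|\ell|/m}.
\end{equation}
Let $\alpha_j^m$ and $\beta_j^m$ be the coefficients $\alpha_j$ and $\beta_j$, translated by $\ell_m$ in both variables. They satisfy \eqref{eq:coeff}. Since $2-2\kappa=s$, Lemma \ref{lem:weak} gives
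\begin{equation}\label{eq:rescaled}
\Big|\sum_j\iint\big(\alpha_j^mD_j\phi^m\,D_j\psi-\beta_j^mD_j^+\phi^m\,D_j^+\psi\big)\dd\nu\Big|
\leq\frac{Ce^{s\ell_m}}{\delta_m}\int e^{2\ell}|\psi|\dd\ell
\end{equation}
for all Lipschitz $\psi$ supported in a fixed compact interval, once $m$ is large.

We first prove compactness. Take $\psi=\zeta^2\phi^m$ with $\zeta\in C_c^\infty(\R)$, and use the identity
\[
D_j\phi^m\,D_j(\zeta^2\phi^m)=\big(D_j(\zeta\phi^m)\big)^2-\phi_j^m(\ell)\phi_j^m(\ell')\big(\zeta(\ell')-\zeta(\ell)\big)^2.
\]
By \eqref{eq:coeff} and \eqref{eq:growth}, the contributions to \eqref{eq:rescaled} of the last term and of the $\beta_j^m$ terms are bounded uniformly for $m>2/s$. Indeed, their integrands vanish unless $\ell$ or $\ell'$ lies in the support of $\zeta$. Including the density of $\nu$, they are $O(|u|^{-s})$ for $|u|\leq1$ and $O(|u|e^{-s|u|/2})$ otherwise. The lower bound for $\alpha_j^m$ now gives
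\[
\sum_j\iint_{|u|\leq1}\frac{\big(D_j(\zeta\phi^m)\big)^2}{|u|^{2+s}}\dd\ell\dd\ell'\leq C_\zeta.
\]
Thus $\phi^m$ is bounded in $H^{(1+s)/2}_{\rm loc}(\R)$, which embeds in $C^{s/2}_{\rm loc}(\R)$. A subsequence converges locally uniformly to some $\phi\in H^{(1+s)/2}_{\rm loc}$. This limit satisfies $|\phi(\ell)|\leq C(1+|\ell|)$ and $d_\phi(0)=1$.

We now pass to the limit in \eqref{eq:rescaled} for a fixed smooth $\psi$. Since $\delta_m\phi^m\to0$ pointwise, we have $\alpha_j^m\to k_0$ and $\beta_j^m\to k_1$ for $u\neq0$. Let $0<\varepsilon<1$. Dominated convergence applies on $\{|u|\geq\varepsilon\}$. By Cauchy--Schwarz, the region $\{|u|<\varepsilon\}$ contributes $O(\varepsilon^{(1-s)/2})$ uniformly in $m$, and the same bound holds for $\phi$. So $\phi$ solves \eqref{eq:linear}. Proposition \ref{prop:liouville} gives $d_\phi(0)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
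Translate the singular point to the origin. Summing the bound of Proposition \ref{prop:decay} over unit intervals shows that $p_0,p_1,p_2$ have a common limit $p_*$ at $-\infty$, and that $|p_j(\ell)-p_*|\leq Ce^{\mu\ell}$. Interpolating with the $C^{1,\gamma_0}$ bound of Lemma \ref{lem:arcs}, we find $0<\gamma\leq\gamma_0/2$ such that
\[
\|p_j-p_*\|_{C^{1,\gamma_0/2}([\ell-1,\ell])}\leq Ce^{\gamma\ell},\qquad\forall\,\ell\leq\ell_0.
\]
The interfaces are the curves $c_j(r):=re^{i(2\pi j/3+p_j(\log r))}$, and
\[
c_j'(r)=\big(1+ip_j'(\log r)\big)e^{i(2\pi j/3+p_j(\log r))}.
\]
Therefore $|c_j'(r)-e^{i(2\pi j/3+p_*)}|\leq Cr^\gamma$. For $r/e\leq r'\leq r$, we also have
\[
|c_j'(r)-c_j'(r')|\leq Cr^\gamma\Big(\frac{r-r'}r\Big)^{\gamma_0/2}\leq C(r-r')^\gamma.
\]
So each $c_j$ is $C^{1,\gamma}$ up to $r=0$, and the three tangent directions differ by $2\pi/3$.

An isoperimetric cluster with $N\geq3$ has finitely many singular points by Theorem \ref{thm:known}, and at least one by Lemma \ref{lem:earnshaw}. They are the vertices of a finite graph in which every vertex has degree three, so their number is even.
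\end{proof}

\appendix
\section{Entire minimizers}\label{app:entire}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
For a minimizing cone $g$, let $\Theta(g)$ be the constant value of $\Theta_g(0,\cdot)$. Let $H$ be a pair of half-planes. Monotonicity at a regular point of $Y$ gives $\Theta(Y)\geq\Theta(H)\geq0$.

Let $f$ be minimizing and nonconstant. By Theorem \ref{thm:known}(iv), there are $r_k\to\infty$ such that $f(r_k\,\cdot)$ converges to a minimizing cone $f_\infty$. For every $x$, the sequence $f(x+r_k\,\cdot)$ has the same limit. So $\Theta_f(x,r)\uparrow\Theta(f_\infty)$ as $r\to\infty$. It is enough to find a point $x$ with a tangent cone $g$ satisfying $\Theta(g)\geq\Theta(f_\infty)$. Then $\Theta_f(x,\cdot)$ is constant, so $f(x+\cdot)$ is a cone.

If $f_\infty$ is constant or a pair of half-planes, any $x\in\partial f$ will do, by Theorem \ref{thm:cones}. Suppose that $f_\infty=Y$. By Theorem \ref{thm:known}(iii), some large circle meets $\partial f$ transversally in exactly three points. A compact one-dimensional manifold has an even number of boundary points, so there is a singular point $x$ inside this circle. Its tangent cone is $Y$.
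\end{proof}

\section{Triple junctions in higher dimensions}

\begin{proof}[Proof of Corollary \ref{cor:product}]
We indicate the dimension by a subscript. For $(x,z)\in\R^2\times\R^{n-2}$, let $F(x,z):=Y(x)$. Let $F+\delta$ be a competitor of finite energy in a ball $B$. Then
\begin{equation}\label{eq:product}
\En_n(F+\delta;B)-\En_n(F;B)=\En_n(\delta;\R^n)+2\int\ip{\delta}{\mathcal L_nF},
\end{equation}
where $\mathcal L_nF(X):=\int(F(X)-F(X'))K_n(X-X')\dd X'$. This integral converges absolutely off $\partial F$, and it is $O(\operatorname{dist}(X,\partial F)^{-s})$.

There is $c>0$ such that $\int K_n(x,z)\dd z=cK_2(x)$. Hence $\mathcal L_nF(x,z)=c\,\mathcal L_2Y(x)$. The Fourier multiplier of the quadratic form $\En_n(\cdot\,;\R^n)$ is
\[
\int(1-\cos\ip\xi X)K_n(X)\dd X=C_n|\xi|^s.
\]
Taking $\xi\in\R^2\times\{0\}$ shows that $C_n=cC_2$. Since $|\xi|\geq|(\xi_1,\xi_2)|$, Plancherel's Theorem gives
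\[
\En_n(\delta;\R^n)\geq c\int\En_2(\delta(\cdot,z);\R^2)\dd z.
\]
So \eqref{eq:product} is at least $c$ times the integral over $z$ of the planar energy difference between $Y+\delta(\cdot,z)$ and $Y$. This difference is nonnegative by Theorem \ref{thm:cones}.
\end{proof}

\end{document}
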